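\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Oc}{\mathbb{O}}
\newcommand{\mH}{\mathcal{H}}
\newcommand{\mA}{\mathcal{A}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}

\title[Equivariant Sweepouts and Minimizing Hypercones]{Equivariant Sweepouts and Area-Minimizing Hypercones of Large Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

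\begin{document}

\begin{abstract}
We construct area-minimizing hypercones in $\R^{n+1}$ from an equivariant min-max problem on the unit sphere. For $n$ odd, the cyclic group of order $d$ acts on $S^n$ by complex scalars, and we consider the sweepouts obtained by rotating one invariant hypersurface. An averaging argument shows that the cone over an optimal hypersurface is area-minimizing whenever $d(d+n-1)\leq n^2/4$. It follows that the largest density of an area-minimizing hypercone in $\R^{n+1}$ grows like $\sqrt n$, and we determine it asymptotically up to a factor of two. As a further application, the octonionic cones $\{\re(x_1(x_2\cdots x_k))=0\}\subset\R^{8k}$ are area-minimizing. For $k=3$, this gives an area-minimizing hypersurface in Euclidean space whose singular set is not a manifold.
\end{abstract}

\maketitle

\section{Introduction}

Area-minimizing hypercones are the local models for the singularities of area-minimizing hypersurfaces. Simons \cite{Simons} showed that those in $\R^{n+1}$ are flat for $n\leq 6$, and Bombieri-De Giorgi-Giusti \cite{BDG} found the first singular one in $\R^8$. Lawson \cite{Lawson} then obtained many homogeneous examples. Through the work of Ferus-Karcher \cite{FK}, Lawlor \cite{Lawlor} and Tang-Zhang \cite{TZ}, among others, the list was extended to most cones over minimal isoparametric hypersurfaces. These cones and their products with Euclidean spaces share two features. Their densities are bounded independently of the dimension, and their singular sets are linear subspaces.

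Does every area-minimizing hypercone have these two features? Much is known about small densities. Ilmanen-White \cite{IW} proved the lower bound $\sqrt2$ for topologically nontrivial minimizing cones with an isolated singularity, and the preprint \cite{SY} identifies the least area of a non-equatorial closed minimal hypersurface in a sphere. In the other direction, comparison with a part of the unit sphere gives an upper bound asymptotic to $\sqrt{\pi n/2}$. To the best of our knowledge, it has not been decided whether any growth in $n$ actually occurs. As for singular sets, they are rectifiable by Naber-Valtorta \cite{NV}. Stratified examples are known in higher codimension by Kerckhove-Lawlor \cite{KL}, and Simon \cite{Simon} realized arbitrary closed sets for stable hypersurfaces in smooth non-Euclidean metrics. We know of no earlier example in Euclidean space and codimension one in which the singular set of a minimizer branches.

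Our approach borrows the use of symmetry and one averaging step from the equivariant min-max theory of T. Wang \cite{Wang}, which builds on Ketover \cite{Ketover} and Z. Liu \cite{Liu}. There, the min-max procedure is run among $G$-invariant cycles, and the resulting widths are estimated from above and below. Minimality against invariant competitors is upgraded to minimality against all competitors by averaging over $G$ \cite[Proposition 6.2]{Wang}, an idea that goes back to \cite{Lawson}. We use the symmetry to force the width to be large, and we use averaging to pass from the sphere to the cone.

The main difficulty is that our hypersurface is not explicit. In high dimensions it may be singular, and there is no pointwise bound on its curvature, so Lawlor's criterion \cite{Lawlor} cannot be applied. In our sweepouts, every slice is a rotation of the first one, so the min-max problem is a minimization. An optimal slice then minimizes area in each of a large family of regions, each having half the volume of the sphere. Averaging over this family gives a trace inequality on the sphere, which turns out to be equivalent to the minimizing property of the cone.

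Let $\Theta_n$ be the supremum of the densities of all area-minimizing hypercones in $\R^{n+1}$. Throughout, a hypercone is the boundary of a set, so it has multiplicity one. Our main result is the following.

\begin{theorem}\label{main.thm}
For every $n\geq 2$,
$$\frac{n-5}{\sqrt{2\pi n}}\ \leq\ \Theta_n\ \leq\ \frac{2n}{\sqrt{2\pi(n-1)}}.$$
In particular, there are area-minimizing hypercones of arbitrarily large density.
\end{theorem}

The two bounds differ asymptotically by a factor of two, and the upper one improves the classical bound by the factor $2/\pi$. The lower bound comes from a family of cones indexed by an integer $d$. Write $\lambda_d=d(d+n-1)$ and $\kappa_n=\int_0^\pi\sin^{n-1}t\,dt$.

\begin{theorem}\label{Thm:family}
Let $n$ be odd, and let $d\geq1$ satisfy $\lambda_d\leq n^2/4$. Then there is an area-minimizing hypercone in $\R^{n+1}=\mathbb C^{(n+1)/2}$ whose two sides are exchanged by multiplication by $e^{i\pi/d}$, and whose density $\Theta$ satisfies
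$$\frac{\kappa_n}{\pi}\sqrt{\lambda_d}\ \leq\ \Theta\ \leq\ \frac{2\kappa_n}{\pi}\sqrt{\lambda_d}.$$
\end{theorem}

The same trace inequality, applied on $S^7$, answers the question about singular sets. Let $\Oc=\R^8$ denote the octonions.

\begin{theorem}\label{Thm:octonion}
For every $k\geq2$, the cone
$$\mathcal C_k:=\big\{(x_1,\dots,x_k)\in\Oc^k:\ \re\big(x_1(x_2(\cdots x_k))\big)=0\big\}\subset\R^{8k}$$
is area-minimizing, and its singular set is $\bigcup_{i<j}\{x_i=x_j=0\}$. Hence, for $k\geq3$, it is not a cylinder over a cone with an isolated singularity. The singular set of $\mathcal C_3\subset\R^{24}$ is not a topological manifold at the origin.
\end{theorem}

The cubic $\mathcal C_3$ is known to be stationary (see \cite{NTV}), and the use of orthogonal multiplications to produce minimal submanifolds is familiar from the theory of harmonic morphisms \cite{BW}. The point of Theorem \ref{Thm:octonion} is the minimizing property. We also borrow three classical devices. Our trace inequalities are the dual form of the subcalibrations of De Philippis-Paolini \cite{DPP}. The computation in Section \ref{Sec:average} is a $BV$ analog of the IMS localization formula \cite{CFKS}. The test functions in Sections \ref{Sec:upper} and \ref{Sec:lower} follow P\'olya's method of parallel sets \cite{Polya}.

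\subsection*{Outline}
Section \ref{Sec:pre} fixes the notations and characterizes minimizing cones by a trace inequality on the link. In Section \ref{Sec:minmax}, we set up the min-max problem for rotating sweepouts. The averaging argument is carried out in Section \ref{Sec:average}. Upper and lower bounds of the density are given in Sections \ref{Sec:upper} and \ref{Sec:lower}, which completes the proofs of Theorems \ref{main.thm} and \ref{Thm:family}. Theorem \ref{Thm:octonion} is proved in Section \ref{Sec:octonion}.

\section{Preliminary}\label{Sec:pre}

We assume $n\geq2$ throughout. For sets of finite perimeter and minimizing sets, we refer to \cite{Giusti}.

\subsection{Basic notations}
We use the following notations:
\begin{itemize}
\item $\sigma_n$: the volume of the unit sphere $S^n\subset\R^{n+1}$;
\item $|E|$, $E^c$: the volume and the complement of $E\subset S^n$;
\item $|D1_F|$: the perimeter measure of a set $F$ in $S^n$ or in $\R^{n+1}$;
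\item $\Per(F;U):=|D1_F|(U)$, and $\Per(E):=\Per(E;S^n)$;
\item $\bC(E):=\{r\theta: r>0,\ \theta\in E\}$: the cone over $E\subset S^n$.
\end{itemize}
We have $\kappa_n=\sigma_n/\sigma_{n-1}$. The sequence $\kappa_n$ is decreasing and $\kappa_n\kappa_{n+1}=2\pi/n$, so
\begin{equation}\label{Eq:wallis}
\sqrt{2\pi/n}\ \leq\ \kappa_n\ \leq\ \sqrt{2\pi/(n-1)}.
\end{equation}

A set $F\subset\R^{n+1}$ of locally finite perimeter is \emph{minimizing} if $\Per(F;B)\leq\Per(F';B)$ whenever $B$ is a ball and $F\triangle F'\subset\subset B$. After a modification on a null set, such an $F$ is open, and $\partial F$ is a smooth minimal hypersurface outside a closed set of dimension at most $n-7$. Moreover, a point of $\partial F$ is regular if some tangent cone there lies in a half-space.

If $E\subset S^n$ has finite perimeter, then $|D1_{\bC(E)}|=r^{n-1}dr\otimes|D1_E|$ in polar coordinates. An \emph{area-minimizing hypercone} is the boundary of a minimizing set $\bC(E)$ with $0<|E|<\sigma_n$. Its \emph{density} is
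$$\Theta(\bC(E)):=\Per(E)/\sigma_{n-1}.$$

\subsection{Minimizing sets and trace inequalities}
We first turn comparison with sets into an inequality for functions.

\begin{lemma}\label{Lem:cut}
Let $F$ be a set of locally finite perimeter in $S^n$ or in $\R^{n+1}$, let $U$ be a bounded open set, and let $f\geq0$ be a Lipschitz function with compact support in $U$. Suppose $\Per(F\setminus\{f\geq t\};U)\geq\Per(F;U)$ for all $t>0$. Then
\begin{equation}\label{Eq:trace}
\int f\,d|D1_F|\ \leq\ \int_F|\nabla f|.
\end{equation}
\end{lemma}

\begin{proof}
After scaling, we can assume $f<1$. Let $w:=(1-f)1_F$. The product rule gives
$$|Dw|(U)=\int_U(1-f)\,d|D1_F|+\int_F|\nabla f|.$$
On the other hand, $\{w>s\}=F\setminus\{f\geq 1-s\}$ for $s\in(0,1)$. Hence $|Dw|(U)\geq\Per(F;U)$ by the co-area formula, and (\ref{Eq:trace}) follows.
\end{proof}

\begin{lemma}\label{Lem:char}
Let $F\subset\R^{n+1}$ have locally finite perimeter. If $F$ is minimizing, then $F$ and $F^c$ satisfy \eqref{Eq:trace} for all Lipschitz $f\geq0$ with compact support. Conversely, if $F$ and $F^c$ satisfy \eqref{Eq:trace} for all nonnegative $f\in C^\infty_c(\R^{n+1})$, then $F$ is minimizing.
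\end{lemma}

\begin{proof}
The first statement follows from Lemma \ref{Lem:cut}. For the converse, let $F'$ have locally finite perimeter and $F\triangle F'\subset\subset B$. Take $\eta\in C_c^\infty(B)$ with $0\leq\eta\leq1$ and $\eta=1$ near the closure of $F\triangle F'$. Let $w_\epsilon$ be the mollification of $1_{F'}$. We apply (\ref{Eq:trace}) to $F$ with $f=\eta(1-w_\epsilon)$ and to $F^c$ with $f=\eta w_\epsilon$. The sum of the two inequalities gives
$$\int\eta\,d|D1_F|\ \leq\ \int\eta|\nabla w_\epsilon|+\int|\nabla\eta|\,|1_F-w_\epsilon|.$$
As $\epsilon\to0$, the last term tends to $\int|\nabla\eta||1_F-1_{F'}|=0$. Thus $\int\eta\,d|D1_F|\leq\int\eta\,d|D1_{F'}|$. The two perimeter measures agree where $\eta\neq1$, so $\Per(F;B)\leq\Per(F';B)$.
\end{proof}

For a cone, these inequalities can be reduced to the link.

\begin{definition}
Let $a>0$. A set $E\subset S^n$ of finite perimeter has \emph{property $(T_a)$} if
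\begin{equation}\label{Eq:Ta}
\int g\,d|D1_E|\ \leq\ \int_E\sqrt{|\nabla g|^2+a^2g^2}
\end{equation}
for every Lipschitz function $g\geq0$ on $S^n$.
\end{definition}

Note that $(T_a)$ implies $(T_b)$ for every $b\geq a$.

\begin{proposition}\label{Prop:criterion}
The cone $\bC(E)$ is minimizing if and only if $E$ and $E^c$ have property $(T_n)$.
\end{proposition}

\begin{proof}
Suppose $E$ has property $(T_n)$, and let $f\in C^\infty_c(\R^{n+1})$ be nonnegative. Define $g(\theta):=\int_0^\infty f(r\theta)r^{n-1}dr$. Differentiating in $\theta$ and integrating by parts in $r$, we find
$$\int_0^\infty\nabla f(r\theta)\,r^n\,dr=\nabla g(\theta)-n\,g(\theta)\,\theta,$$
and the two vectors on the right are orthogonal. Therefore
$$\int f\,d|D1_{\bC(E)}|=\int g\,d|D1_E|\leq\int_E\sqrt{|\nabla g|^2+n^2g^2}\leq\int_{\bC(E)}|\nabla f|.$$
If the same holds for $E^c$, then $\bC(E)$ is minimizing by Lemma \ref{Lem:char}.

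Conversely, suppose $\bC(E)$ is minimizing. It is enough to check (\ref{Eq:Ta}) for $g>0$. Take a smooth nonincreasing function $\eta\geq0$ on $[0,\infty)$ which is constant near $0$, has compact support, and satisfies $\int_0^\infty\eta(s)s^{n-1}ds=1$. Then $\int_0^\infty|\eta'(s)|s^nds=n$. For $h:=g^{1/n}$ and $f(r\theta):=\eta(r/h(\theta))$, we have
$$\int_0^\infty f\,r^{n-1}dr=g,\qquad \int_0^\infty|\nabla f|\,r^ndr=nh^{n-1}\sqrt{h^2+|\nabla h|^2}=\sqrt{|\nabla g|^2+n^2g^2}.$$
So (\ref{Eq:trace}) for $\bC(E)$ is exactly (\ref{Eq:Ta}) with $a=n$. The argument for $E^c$ is the same.
\end{proof}

\subsection{Parallel sets of a link}
The next lemma is the comparison of Heintze-Karcher \cite{HK}, in the form used by Gromov \cite{Gromov} for singular hypersurfaces.

\begin{lemma}\label{Lem:parallel}
Suppose $\bC(E)$ is minimizing and $0<|E|<\sigma_n$. Then there is a Lipschitz function $v:S^n\to[0,|E|]$ such that
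\begin{itemize}
\item[(i)] $v=0$ outside $E$, and $v$ is invariant under every isometry preserving $E$;
\item[(ii)] $|\nabla v|\leq\Per(E)$;
\item[(iii)] $\int_Eq(v)=\int_0^{|E|}q(s)\,ds$ for every continuous function $q$.
\end{itemize}
\end{lemma}

\begin{proof}
We take $E$ open, as in the regularity theory, and let $\delta:=\dist(\cdot,E^c)$. Given $x\in E$, let $y\in\partial E$ be a nearest point. The ball of radius $\delta(x)$ about $x$ lies in $E$ and touches $\partial E$ at $y$. Hence the tangent cones of $\partial\bC(E)$ at $y$ lie in a half-space, and $y$ is a regular point. Thus $x=\exp_y(t\nu)$, where $t=\delta(x)$ and $\nu$ is the inward unit normal.

The Jacobian of the normal exponential map at $(y,t)$ is $\prod_{i=1}^{n-1}(\cos t-k_i\sin t)$, where the $k_i$ are the principal curvatures at $y$. Every factor is nonnegative because $y$ is a nearest point. Since $\sum k_i=0$, the product is at most $\cos^{n-1}t\leq1$. By the area formula, the function $V(t):=|\{x\in E:\delta(x)<t\}|$ is Lipschitz with constant $\Per(E)$.

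Let $v:=V\circ\delta$. Then (i) and (ii) are clear, and (iii) holds because $V$ is the continuous distribution function of $\delta$ on $E$.
\end{proof}

\section{Min-max for Rotating Sweepouts}\label{Sec:minmax}

In this section and the next, $n+1=2m$ is even and $S^n\subset\mathbb C^m$. Fix $d\geq1$. Let $\zeta:=e^{i\pi/d}$ act by scalar multiplication, and let $G\cong\mathbb Z_d$ be the group generated by $\zeta^2$.

\begin{definition}
A set $E\subset S^n$ of finite perimeter is \emph{twisted} if $\zeta E=E^c$ up to a null set. The associated \emph{rotating sweepout} is
$$\Phi_E(s):=\partial\big(e^{i\pi s/d}E\big),\qquad s\in[0,1].$$
The \emph{width} of the class of rotating sweepouts is
$$\bL_d:=\inf_{E\text{ twisted}}\ \sup_{s\in[0,1]}\mathbf M(\Phi_E(s)),$$
where $\mathbf M$ is the mass. A twisted set attaining $\bL_d$ is called \emph{optimal}.
\end{definition}

A twisted set is $G$-invariant and has volume $\sigma_n/2$. The map $\Phi_E$ is a loop of $G$-invariant mod $2$ boundaries along which the two sides are exchanged, so it is a $(G,1)$-sweepout in the sense of \cite[Section 7]{Wang}. Equivalently, $\partial E$ is a $\mathbb Z_{2d}$-invariant cycle that bounds no $\mathbb Z_{2d}$-invariant set. Such equivariant homology classes are studied in \cite{Wang26,LW}. All slices of $\Phi_E$ have mass $\Per(E)$, so no pull-tight procedure is needed.

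\begin{lemma}\label{Lem:exist}
An optimal set exists. If $E$ is optimal, so is $E^c$.
\end{lemma}

\begin{proof}
The set $\{\re z_1^d>0\}$ is twisted, so $\bL_d<\infty$. A minimizing sequence has a subsequence converging in $L^1$. The limit is twisted, and it is optimal by the lower semicontinuity of the perimeter. Finally, $E^c$ is twisted and has the same perimeter as $E$.
\end{proof}

The following lemma replaces the almost minimizing property.

\begin{lemma}\label{Lem:half}
Let $E$ be optimal, and let $\varphi$ be a continuous function with $\varphi\circ\zeta=-\varphi$. If $f\geq0$ is a $G$-invariant Lipschitz function vanishing on $\{\varphi\leq0\}$, then
$$\int f\,d|D1_E|\leq\int_E|\nabla f|.$$
\end{lemma}

\begin{proof}
Fix $t>0$ and let $W:=\{f\geq t\}$. By Lemma \ref{Lem:cut}, it suffices to show that $\Per(E\setminus W)\geq\Per(E)$. We can assume the left side is finite.

The compact sets $W$ and $\zeta W$ lie in the disjoint open sets $\{\varphi>0\}$ and $\{\varphi<0\}$, and $\zeta^2W=W$. Let $E':=(E\setminus W)\cup\zeta W$. Then
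$$\zeta E'=(E^c\setminus\zeta W)\cup W=(E')^c.$$
Since the perimeter is local,
$$\Per(E')-\Per(E)=\big[\Per(E\setminus W)-\Per(E)\big]+\big[\Per(E\cup\zeta W)-\Per(E)\big].$$
The two brackets are equal because $E\cup\zeta W=\zeta\big((E\setminus W)^c\big)$. Thus $E'$ is twisted, and the left side is nonnegative by optimality.
\end{proof}

\section{Averaging and the Minimizing Property}\label{Sec:average}

We now average twice. The average over $G$ removes the invariance of the test function, and the average over the unitary group $U(m)$ removes the restriction on its support.

\begin{theorem}\label{Thm:average}
Every optimal set $E$ has property $(T_a)$ with $a=2\sqrt{\lambda_d}$. Consequently, $\bC(E)$ is minimizing if $\lambda_d\leq n^2/4$.
\end{theorem}

\begin{proof}
Let $g\geq0$ be Lipschitz, and let $\bar g:=\frac1d\sum_{\gamma\in G}g\circ\gamma$. Since $E$ is $G$-invariant, replacing $g$ by $\bar g$ does not change the left side of (\ref{Eq:Ta}). By convexity, it does not increase the right side. So we can assume $g$ is $G$-invariant.

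The function $\varphi(z):=\re z_1^d$ satisfies $\varphi\circ\zeta=-\varphi$ and $-\Delta\varphi=\lambda_d\varphi$ on $S^n$. Let $\psi:=c\max\{\varphi,0\}$, with $c>0$ chosen so that $\psi^2$ has mean value $1$. Multiplying the eigenvalue equation by $\psi$ and integrating, we see that $|\nabla\psi|^2$ has mean value $\lambda_d$.

For $A\in U(m)$, set $\psi_A:=\psi\circ A$, and let $dA$ be the Haar probability measure. For fixed $z\in S^n$, the point $Az$ is uniformly distributed on $S^n$. Hence, at every point of $S^n$,
\begin{equation}\label{Eq:partition}
\int\psi_A^2\,dA=1,\qquad\int\psi_A\nabla\psi_A\,dA=0,\qquad\int|\nabla\psi_A|^2\,dA=\lambda_d.
\end{equation}
The second identity is the derivative of the first.

Each $A$ commutes with $\zeta$. Thus Lemma \ref{Lem:half} applies to $f_A:=g\psi_A^2$, with $\varphi\circ A$ in place of $\varphi$. Integrating in $A$ and using the first identity in (\ref{Eq:partition}), we get
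\begin{equation}\label{Eq:avg}
\int g\,d|D1_E|\ \leq\ \int_E\Big(\int|\nabla f_A|\,dA\Big).
\end{equation}
By the Cauchy-Schwarz inequality and (\ref{Eq:partition}), almost everywhere on $S^n$,
\begin{align*}
\int|\nabla f_A|\,dA&=\int\psi_A\,\big|\psi_A\nabla g+2g\nabla\psi_A\big|\,dA\\
&\leq\Big(\int\big|\psi_A\nabla g+2g\nabla\psi_A\big|^2dA\Big)^{1/2}
=\sqrt{|\nabla g|^2+4\lambda_d\,g^2}.
\end{align*}
Together with (\ref{Eq:avg}), this is property $(T_a)$ with $a=2\sqrt{\lambda_d}$.

The set $E^c$ is also optimal, so it has the same property. If $2\sqrt{\lambda_d}\leq n$, then both sets have property $(T_n)$, and Proposition \ref{Prop:criterion} applies.
\end{proof}

\begin{remark}
The constant $n^2/4$ also appears in the linear theory. By \cite{Simons}, the cone over a smooth closed two-sided minimal hypersurface of $S^n$ is stable exactly when the first eigenvalue of the Jacobi operator of that hypersurface is at least $-n^2/4$.
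\end{remark}

\section{Upper Bounds of the Density}\label{Sec:upper}

In this section, $n\geq2$ is arbitrary. We test the trace inequality with a function that is constant on the parallel sets of the link.

\begin{proposition}\label{Prop:upper}
Suppose $\bC(E)$ is minimizing, $0<|E|<\sigma_n$, and both $E$ and $E^c$ have property $(T_a)$. Then
$$\Theta(\bC(E))\leq\frac{a\,\kappa_n}{\pi}.$$
\end{proposition}

\begin{proof}
We can assume $|E|\leq\sigma_n/2$. Write $P:=\Per(E)$ and $S:=a|E|/P$. We claim that $S\geq\pi/2$.

Suppose $S<\pi/2$, and define
$$\gamma(s):=\frac{\cos S}{\cos(S-s)},\qquad s\in[0,S].$$
Then $\gamma(0)=1$ and $\sqrt{\gamma^2+\gamma'^2}=\cos S/\cos^2(S-s)$. Let $v$ be given by Lemma \ref{Lem:parallel}, and apply (\ref{Eq:Ta}) to $g:=\gamma(av/P)$. This function equals $1$ on $\partial E$. By Lemma \ref{Lem:parallel} (ii) and (iii),
$$P\ \leq\ a\int_E\sqrt{\gamma^2+\gamma'^2}\,\Big(\frac{av}{P}\Big)\ =\ P\int_0^S\frac{\cos S}{\cos^2(S-s)}\,ds\ =\ P\sin S,$$
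which is a contradiction.

Hence $P\leq2a|E|/\pi\leq a\sigma_n/\pi$. Dividing by $\sigma_{n-1}$ finishes the proof.
\end{proof}

By Proposition \ref{Prop:criterion}, we can take $a=n$ for every minimizing cone. With (\ref{Eq:wallis}), this gives the following.

\begin{corollary}\label{Cor:upper}
Every area-minimizing hypercone in $\R^{n+1}$ has density at most
$$\frac{n\kappa_n}{\pi}\leq\frac{2n}{\sqrt{2\pi(n-1)}}.$$
\end{corollary}

\section{Lower Bounds of the Density}\label{Sec:lower}

We now show that the symmetry makes the width large. The reason is that a function which changes sign under $\zeta$ has no low frequencies.

\begin{lemma}\label{Lem:gap}
Let $n$ be odd, and let $u$ be a Lipschitz function on $S^n$ with $u\circ\zeta=-u$. Then $\int|\nabla u|^2\geq\lambda_d\int u^2$.
\end{lemma}

\begin{proof}
Composition with $\zeta$ is unitary on $L^2(S^n;\mathbb C)$, and it multiplies the monomial $z^\alpha\bar z^\beta$ by $e^{i\pi(|\alpha|-|\beta|)/d}$. This factor is not $-1$ when $|\alpha|+|\beta|<d$. Therefore $u$ is orthogonal to all spherical harmonics of degree less than $d$.
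\end{proof}

\begin{proposition}\label{Prop:lower}
Let $n$ be odd and $\lambda_d\leq n^2/4$. Then
$$\bL_d\geq\frac{\sigma_n}{\pi}\sqrt{\lambda_d}.$$
\end{proposition}

\begin{proof}
Let $E$ be optimal. By Theorem \ref{Thm:average}, the cone $\bC(E)$ is minimizing, so Lemma \ref{Lem:parallel} provides a $G$-invariant function $v$. Recall that $|E|=\sigma_n/2$. Define
$$w:=\sin(\pi v/\sigma_n),\qquad u:=w-w\circ\zeta.$$
Then $u\circ\zeta=-u$. Moreover, $w$ vanishes outside $E$ and $w\circ\zeta$ vanishes on $E$, so $u$ and $w$ have the same Rayleigh quotient. By Lemma \ref{Lem:parallel} (ii) and (iii),
$$\int|\nabla w|^2\leq\Big(\frac{\pi\bL_d}{\sigma_n}\Big)^2\int_0^{\sigma_n/2}\cos^2\frac{\pi s}{\sigma_n}\,ds=\Big(\frac{\pi\bL_d}{\sigma_n}\Big)^2\int w^2.$$
The result now follows from Lemma \ref{Lem:gap}.
\end{proof}

\subsection{Proofs of Theorems \ref{main.thm} and \ref{Thm:family}}

\begin{proof}[Proof of Theorem \ref{Thm:family}]
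Let $E$ be an optimal set, which exists by Lemma \ref{Lem:exist}. By Theorem \ref{Thm:average}, the cone $\bC(E)$ is minimizing, and $E$, $E^c$ have property $(T_a)$ with $a=2\sqrt{\lambda_d}$. Its density is $\bL_d/\sigma_{n-1}$. The two bounds are Propositions \ref{Prop:lower} and \ref{Prop:upper}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main.thm}]
The upper bound is Corollary \ref{Cor:upper}. For $n\leq8$, the lower bound is less than $1$, which is the density of a hyperplane.

Let $n\geq9$ be odd, and let $d\geq1$ be the largest integer with $\lambda_d\leq n^2/4$. Since $\lambda_d\geq dn$, we have $d\leq n/4$. Hence $\lambda_{d+1}-\lambda_d=2d+n\leq3n/2$, and
$$\lambda_d>\frac{n^2}{4}-\frac{3n}{2}\geq\frac{(n-4)^2}{4}.$$
By Theorem \ref{Thm:family} and (\ref{Eq:wallis}), there is an area-minimizing hypercone in $\R^{n+1}$ with density at least
$$\frac{n-4}{2\pi}\,\kappa_n\geq\frac{n-4}{\sqrt{2\pi n}}.$$

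If $n\geq10$ is even, take the cone just constructed in $\R^n$ and form its product with $\R$. The product is minimizing and has the same density, which is at least $(n-5)/\sqrt{2\pi(n-1)}$.
\end{proof}

\subsection{Applications}
Extending the theorem of Hardt-Simon \cite{HS} to cones with arbitrary singular sets, Z. Wang \cite{ZWang} proved the following. For every area-minimizing hypercone $\partial\bC(E)$, there is a minimizing set $F\subset\bC(E)$ such that $\partial F$ is smooth and properly embedded, and $tF\to\bC(E)$ as $t\to0$. Perimeter measures converge along convergent sequences of minimizing sets, so Theorem \ref{main.thm} has a smooth counterpart.

\begin{corollary}
For every $n\geq2$, there is a smooth, properly embedded, area-minimizing boundary $\Sigma\subset\R^{n+1}$ with
$$\lim_{R\to\infty}\frac{\mH^n(\Sigma\cap B_R)}{\mH^n(\R^n\cap B_R)}\ \geq\ \frac{n-5}{\sqrt{2\pi n}}.$$
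\end{corollary}

\begin{remark}
We do not determine whether $\Theta_n/\sqrt n$ converges. We also do not know whether the optimal sets have smooth boundary. Thus our argument does not decide whether the density is unbounded among minimizing hypercones with an isolated singularity.
\end{remark}

\section{Minimizing Cones with Branching Singular Sets}\label{Sec:octonion}

For $n=7$ and $d=1$, every twisted set has half the volume of $S^7$. By the isoperimetric inequality, the hemisphere $H:=\{\omega\in S^7:\re\omega>0\}$ is optimal. The first statement of Theorem \ref{Thm:average} shows that $H$ has property $(T_a)$ with $a=2\sqrt7<6$. Hence
\begin{equation}\label{Eq:S7}
\int_{\partial H}g\ \leq\ \int_H\sqrt{|\nabla g|^2+36g^2}
\end{equation}
for all Lipschitz $g\geq0$ on $S^7$. We transfer this inequality to $\Oc^k$ by averaging over the fibers of the multiplication map.

Let $\mu(x):=x_1(x_2(\cdots x_k))$ and $F:=\{\re\mu>0\}$. We only use that $\mu$ is linear in each $x_i$ and that $|\mu(x)|=\prod|x_i|$. Write $x_i=r_i\omega_i$ with $r_i>0$ and $\omega_i\in S^7$, and set
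$$Q:=\prod_{i=1}^kr_i,\qquad\rho:=\Big(\sum_{i=1}^kr_i^{-2}\Big)^{1/2}.$$
The Lebesgue measure is $Q^7\,dr\,d\omega_1\cdots d\omega_k$. The set $\{Q=0\}$ has codimension $8$, so it is negligible in all the integrals below.

Let $T:=(S^7)^k$. Fix an index $i$ and the points $\omega_j$ for $j\neq i$. The equation $\mu(\omega_1,\dots,\omega_k)=\omega$ is then solved by $\omega_i=R_i\omega$, where $R_i\in O(8)$ depends smoothly on the $\omega_j$ with $j\neq i$. For a continuous function $h$ on $T$, define
\begin{equation}\label{Eq:fiber}
\mA h(\omega):=\int_{(S^7)^{k-1}}h(\omega_1,\dots,R_i\omega,\dots,\omega_k)\prod_{j\neq i}d\omega_j.
\end{equation}
For every continuous function $q$ on $S^7$, we have
\begin{equation}\label{Eq:disint}
\int_Th\cdot(q\circ\mu)=\int_{S^7}q\,\mA h.
\end{equation}
Therefore $\mA h$ does not depend on $i$. For a function on $\Oc^k$, we apply $\mA$ with $r=(r_1,\dots,r_k)$ fixed.

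\begin{lemma}\label{Lem:fiber}
Let $f\in C^\infty_c(\Oc^k)$ be nonnegative, and define $g(\omega):=\int\mA f(r,\omega)\,\rho\,Q^7\,dr$. Then
\begin{itemize}
\item[(i)] $\int f\,d|D1_F|=\int_{\partial H}g$;
\item[(ii)] $\sqrt{|\nabla g|^2+36g^2}\leq\int\mA(|\nabla f|)\,Q^7\,dr$ at every point of $S^7$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $t:=\re\mu/Q=\re\mu(\omega_1,\dots,\omega_k)$. It does not depend on $r$. As a function of $\omega_i$, it is the inner product with a unit vector. Hence $|\nabla t|^2=(1-t^2)\rho^2$. In particular, $\partial F=\{t=0\}$ is smooth in $\{Q>0\}$. If $f$ is supported in $\{Q>0\}$, the co-area formula and (\ref{Eq:disint}) give
$$\int_{\{t=0\}}f=\lim_{\epsilon\to0}\frac1\epsilon\int_{\{0<t<\epsilon\}}f|\nabla t|=\lim_{\epsilon\to0}\frac1\epsilon\int_{\{0<\re\omega<\epsilon\}}\sqrt{1-(\re\omega)^2}\;g(\omega)\,d\omega=\int_{\partial H}g.$$
For general $f$, (i) follows by monotone convergence.

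To prove (ii), let $\nabla_i^\top f\in\R^8$ be the part of the gradient in $x_i$ that is orthogonal to $x_i$. Define
$$X:=\frac1\rho\sum_{i=1}^k\frac{R_i^{-1}\nabla_i^\top f}{r_i},\qquad b:=-\frac1\rho\sum_{i=1}^k\frac{\partial_{r_i}f}{r_i}.$$
The Cauchy-Schwarz inequality gives
\begin{equation}\label{Eq:CS}
|X|^2+b^2\leq|\nabla f|^2.
\end{equation}

Differentiating (\ref{Eq:fiber}) in $\omega$, we obtain $\nabla_\omega\mA f=r_i\,\mA(R_i^{-1}\nabla_i^\top f)$ for every $i$. Multiplying by $r_i^{-2}\rho^{-1}$ and summing over $i$ gives $\rho\nabla_\omega\mA f=\mA X$. Hence
\begin{equation}\label{Eq:tangential}
\int\mA X\,Q^7\,dr=\nabla g.
\end{equation}
For the radial part, a direct computation shows that
$$\sum_{i=1}^k\partial_{r_i}\Big(\frac{Q^7}{\rho\,r_i}\Big)=Q^7\Big(6\rho+\rho^{-3}\sum_{i=1}^kr_i^{-4}\Big)\geq6\rho\,Q^7.$$
Since $Q^7/(\rho r_i)\leq Q^7$ vanishes at $r_i=0$, integration by parts produces no boundary term, and
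\begin{equation}\label{Eq:radial}
\int\mA b\;Q^7\,dr\geq6g.
\end{equation}
Now (ii) follows from (\ref{Eq:CS}), (\ref{Eq:tangential}), (\ref{Eq:radial}) and the triangle inequality for the integral of the vector $(X,b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:octonion}]
The set $F$ is semialgebraic, so it has locally finite perimeter. For nonnegative $f\in C^\infty_c(\Oc^k)$, Lemma \ref{Lem:fiber}, (\ref{Eq:S7}) and (\ref{Eq:disint}) give
$$\int f\,d|D1_F|=\int_{\partial H}g\leq\int_H\int\mA(|\nabla f|)\,Q^7\,dr\,d\omega=\int_F|\nabla f|.$$
The isometry $x_1\mapsto-x_1$ maps $F$ to $F^c$ up to a null set, so $F^c$ satisfies the same inequality. By Lemma \ref{Lem:char}, $F$ is minimizing.

The gradient of $\re\mu$ in $x_i$ has length $\prod_{j\neq i}|x_j|$. Hence $\mathcal C_k$ is smooth wherever at most one of the $x_i$ vanishes. Consider a point at which exactly two coordinates $x_i$, $x_j$ vanish. With the other coordinates fixed, $\re\mu=c\langle x_i,Ax_j\rangle$ for some $c>0$ and $A\in O(8)$. So the tangent cone at this point is $\{\langle x_i,Ax_j\rangle=0\}\times\R^{8k-16}$, which is a cylinder over the Simons cone in $\R^{16}$. Such points are therefore singular. They are dense in $\bigcup_{i<j}\{x_i=x_j=0\}$, and the singular set is closed. This identifies the singular set, which is not a linear subspace when $k\geq3$.

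For $k=3$, the singular set consists of three $8$-dimensional subspaces, any two of which meet only at the origin. Removing the origin disconnects every neighborhood of it in this set. Hence the set is not a topological manifold at the origin.
\end{proof}

\begin{remark}
By approximation, Lemma \ref{Lem:fiber} (i) also applies to the standard Gaussian density. This gives $\Theta(F)=\sqrt{2\pi}\,\mathbb E[\rho]/\kappa_7$, where $\mathbb E$ is the Gaussian expectation. Since $\mathbb E[r_i^{-2}]=1/6$ and $\kappa_7=5\pi/16$, the law of large numbers shows that the density of $\mathcal C_k$ is asymptotic to $16\sqrt k/(5\sqrt{3\pi})$. Thus these algebraic cones also have unbounded density. Their rate is about $0.37\sqrt n$, slightly below the rate $\sqrt{n/2\pi}\approx0.40\sqrt n$ in Theorem \ref{main.thm}.
\end{remark}

\end{document}
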